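\documentclass{article}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{rem}{\begin{remark}\rm}{\end{remark}}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\square$\medskip}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dd}{\mathrm{d}}

\begin{document}
\begin{center}
{\large\bf Compensated compactness beyond genuine nonlinearity:\\ \medskip
a hodograph approach}\\ \bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{center}{\bf Abstract}\end{center}
\noindent
The linear equations for conserved densities and hodograph solutions are used to
study the persistence of oscillations in strictly hyperbolic systems of two
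conservation laws. For a single law, bounded entropy solutions are compact as soon as
the flux is affine on no interval. The analogous statement for systems is shown to be
false, already for the nonlinear wave equation. An explicit deformation of the linear
wave Hamiltonian gives an analytic stress law with exactly two inflection points, both
simple, which has analytic solutions periodic in space and in time. DiPerna's
compactness theorem for one inflection point is therefore sharp. Tartar's functional
equation for the Young measure is then solved for every smooth strictly hyperbolic
system of two laws, on any rectangle in the Riemann invariants. Finally, deformations
by conserved densities show that compactness does hold for an open and dense set of
fluxes, and of Hamiltonians, with no assumption of genuine nonlinearity.

\section{Introduction}

Systems of two conservation laws,
\begin{equation}\label{sys}
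u_t+f(u)_x=0,\qquad u(t,x)\in\RR^2,
\end{equation}
describe long waves in elastic bars, in shallow water and at the interface of two
fluid layers. Much of their theory for large data rests on the fact that nonlinearity
destroys rapid oscillations. For a scalar law the exact condition was found by Tartar
\cite{Ta}: bounded entropy solutions are compact in $L^1_{\rm loc}$ if and only if the
flux is affine on no interval. For systems he showed that the Young measure $\nu$ of a
bounded sequence of entropy solutions satisfies
\begin{equation}\label{tartar}
\av{\eta_1q_2-\eta_2q_1}=\av{\eta_1}\av{q_2}-\av{\eta_2}\av{q_1}
\end{equation}
for any two conserved densities $\eta_i$ with fluxes $q_i$, the brackets denoting
integration against $\nu$. Compactness follows whenever (\ref{tartar}) forces $\nu$ to
be a point mass. For strictly hyperbolic systems the main known results are the
following.
\begin{enumerate}[i)]
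\item DiPerna \cite{DiP} proved that $\nu$ is a point mass when both fields are
genuinely nonlinear. He proved the same for the nonlinear wave equation
\begin{equation}\label{psys}
\xi_t+\sigma_x=0,\qquad \sigma_t+p(\xi)_x=0,\qquad p'>0,
\end{equation}
when the stress $p$ has one inflection point. The hypotheses on $p$ were later
weakened in \cite{Gri,CLL}.
\item Serre \cite{Se} derived necessary conditions on $\nu$ for general systems. He
also treated linearly degenerate systems, where oscillations propagate and $\nu$ is a
weighted tensor product. A kinetic approach is given in \cite{PT}.
\item Periodic solutions of genuinely nonlinear systems form shocks \cite{Lax} and
decay \cite{GL}. Small periodic vibrations of a nonlinear string break down even
without genuine nonlinearity \cite{KM}. Decay follows from compactness in general
\cite{CF}.
\end{enumerate}
The ground between genuine nonlinearity and linear degeneracy has, to our knowledge,
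remained open. Does the absence of linearly degenerate intervals imply compactness, as
it does for one equation? Is this true at least for (\ref{psys}), when $p$ has finitely
many simple inflection points? And what are all the solutions of (\ref{tartar})? The
closest negative results we know are the shock-free periodic solutions of Greenberg
\cite{Gre} and of Greenberg and Rascle \cite{GR}. These concern specially designed wave
equations whose stress laws, as far as we are aware, are defined piecewise. The periodic
sound waves of Temple and Young \cite{TY} use a third, linearly degenerate, field.

We answer the three questions with conserved densities and the hodograph method, tools also used in the study of two-layer flows by
Camassa, Falqui and Ortenzi \cite{CFO}. These authors work in Darboux variables, where
the Poisson structure is fixed and a change of model is a deformation of the
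Hamiltonian alone. They carry the conserved densities along the deformation, subject to
a linear solvability condition, and insert the result in the hodograph formula to obtain
local solutions. Here we are free to choose the deformation. We choose one along which
the densities can be carried exactly, and a linear condition then makes the hodograph
solutions global and periodic.

Section \ref{s2} collects the linear equations we need. In Section \ref{s3} we
construct the periodic solutions, which answer the first two questions in the negative
(Theorem \ref{thmA}). In Section \ref{s4} we find all the solutions of (\ref{tartar})
(Theorem \ref{thmB}); the proof is in the Appendix. In Section \ref{s5} we deform a
system by its own conserved densities and prove that compactness holds for an open and
dense set of systems (Theorem \ref{thmC}). This is then applied to two-layer flows.

\section{Conserved densities and hodograph solutions}\label{s2}

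Throughout, $f$ is $C^\infty$ and $Df$ has real eigenvalues $\lambda<\mu$. In Riemann
invariants, (\ref{sys}) reads
\begin{equation}\label{diag}
w_t+\lambda w_x=0,\qquad z_t+\mu z_x=0 .
\end{equation}
A {\em characteristic rectangle} $Q$ is a set of states which $(w,z)$ map
diffeomorphically onto a product of two compact intervals. We identify $Q$ with its
image, and call the lines $z=$ const horizontal. We set
\[
\Delta=\mu-\lambda,\qquad A=-\lambda_w/\Delta,\qquad B=\mu_z/\Delta .
\]
Genuine nonlinearity means $\lambda_w\ne0$ and $\mu_z\neq0$. The system is of
{\em finite type} at a point if $\partial_w^j\lambda\neq0$ and $\partial_z^k\mu\ne0$
there for some $j,k\ge1$.

A {\em pair} is a smooth solution $(\eta,q)$ of $q_w=\lambda\eta_w$, $q_z=\mu\eta_z$,
that is, a conserved density with its flux. In terms of $\alpha=\mu\eta-q$ and
$\beta=q-\lambda\eta$ these equations become
\begin{equation}\label{ab}
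\alpha_z=B(\alpha+\beta),\qquad \beta_w=A(\alpha+\beta),
\end{equation}
and we have
\begin{equation}\label{det}
\eta=\frac{\alpha+\beta}{\Delta},\qquad
\eta_1q_2-\eta_2q_1=\frac{\alpha_1\beta_2-\alpha_2\beta_1}{\Delta}.
\end{equation}
The hodograph form of (\ref{diag}) is $x_z=\lambda t_z$, $x_w=\mu t_w$. Eliminating $x$
gives
\begin{equation}\label{hod}
t_{wz}+B\,t_w+A\,t_z=0 .
\end{equation}
Equations (\ref{ab}) and (\ref{hod}) are dual: for any two of their solutions, the form
\begin{equation}\label{form}
\eta\,\dd x-q\,\dd t=\alpha\,t_w\,\dd w-\beta\,t_z\,\dd z
\end{equation}
is closed.

A system is in {\em Darboux form} if $u=(\xi,\sigma)$ and $f=(H_\sigma,H_\xi)$, with
$H_{\xi\xi}H_{\sigma\sigma}>0$. Its conserved densities $F$ are then the solutions of
\begin{equation}\label{cons}
F_{\xi\xi}H_{\sigma\sigma}=H_{\xi\xi}F_{\sigma\sigma},
\end{equation}
the equation on which \cite{CFO} is based. System (\ref{psys}) has this form, with
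$H=\sigma^2/2+\int p\,\dd\xi$.

\subsection{The Goursat problem}
We shall use the following classical facts, which are proved by Picard iteration.
Consider
\begin{equation}\label{gour}
X_z=c_{11}X+c_{12}Y,\qquad Y_w=c_{21}X+c_{22}Y,
\end{equation}
with smooth coefficients on $Q$, and let $(w_*,z_*)\in Q$. Smooth data
$X(\cdot,z_*)=\chi$ and $Y(w_*,\cdot)=\psi$ determine a unique smooth solution. It
depends continuously in $C^\infty$ on data and coefficients, and smoothly on $w_*$ and on
parameters. On any subrectangle containing $(w_*,z_*)$ it is bounded by a constant
times the supremum of the data in that subrectangle. In particular, every pair on a
subrectangle extends to $Q$.

When $\psi=0$ the solution is
\begin{equation}\label{rep}
X=g\,\chi(w)+\int_{w_*}^wK_1(y,w,z)\chi(y)\,\dd y,\qquad
Y=\int_{w_*}^wK_2(y,w,z)\chi(y)\,\dd y,
\end{equation}
where $g=\exp\int_{z_*}^zc_{11}\,\dd z'>0$ and the kernels are smooth. Indeed, let $U^y$
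be the solution with $X(\cdot,z_*)=1$ and $Y(y,\cdot)=0$. Then
$\chi(w_*)U^{w_*}+\int_{w_*}^w\chi'(y)U^y\,\dd y$ solves the problem, and an integration
by parts gives (\ref{rep}). A symmetric formula holds when $\chi=0$.

\subsection{Young measures}
A {\em solution of Tartar's equation} is a probability measure on $Q$ which satisfies
(\ref{tartar}) for any two pairs. By dominated convergence it also satisfies
(\ref{tartar}) for bounded pointwise limits of pairs.

The link with compactness is the theorem of Murat and Tartar \cite{Ta,Da}. Let $u_k$
take values in $Q$, and let $\eta(u_k)_t+q(u_k)_x$ be precompact in $H^{-1}_{\rm loc}$
for every pair. Then the Young measure of any subsequence solves Tartar's equation at
almost every $(t,x)$. If it is almost everywhere a point mass, the subsequence converges
in $L^1_{\rm loc}$. When some density has a positive definite Hessian, the hypothesis
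holds for {\em entropy solutions}, by which we mean weak solutions with
$\eta_t+q_x\le0$ for every convex density.

\section{A deformation of the linear wave equation}\label{s3}

For (\ref{psys}) put $c=\sqrt{p'}$ and $s=\int c\,\dd\xi$. Then $w=\sigma-s$ and
$z=\sigma+s$ are Riemann invariants, with $\lambda=-c$ and $\mu=c$. Conversely, a
positive function $c(s)$ defines a stress law through
\begin{equation}\label{stress}
\xi=\int_0^s\frac{\dd s'}{c(s')},\qquad p=\int_0^sc(s')\,\dd s' .
\end{equation}
We choose, with a large parameter $L$,
\begin{equation}\label{speed}
c=\Big(\frac MP\Big)^2,\qquad P=L+s+\sin s\cos s,\qquad M=L+s-\sin s\cos s .
\end{equation}
This is a deformation, of size $1/L$, of the linear law $p=\xi$. The general solution of
the linear equation can be carried along it in closed form.

\begin{prop}\label{exact}
Let $W(\theta)$ and $Z(\phi)$ be smooth real functions. Put $\sigma=(Z+W)/2$ and
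$s=(Z-W)/2$, and assume $L+s>1$. Define real functions $C,S$ by
\begin{equation}\label{CS}
C+iS=e^{-i\sigma}\Big(\int_0^\phi e^{iZ}\,\dd\phi'-\int_0^\theta e^{iW}\,\dd\theta'\Big).
\end{equation}
Then the functions
\begin{equation}\label{tx}
t=\theta+\phi+\frac{2S\cos s}{M},\qquad x=\theta-\phi+\frac{2C\sin s}{P}
\end{equation}
satisfy $x_\phi=-c\,t_\phi$ and $x_\theta=c\,t_\theta$.
\end{prop}

\begin{proof}
We have $P'=2\cos^2s$, $M'=2\sin^2s$ and $P-M=2\sin s\cos s$. Hence
\[
\Big(\frac{\cos s}{M}\Big)'=-\frac{P\sin s}{M^2},\qquad
\Big(\frac{\sin s}{P}\Big)'=\frac{M\cos s}{P^2}.
\]
Differentiating (\ref{CS}) gives
\begin{align*}
C_\phi&=\tfrac12Z'S+\cos s, & S_\phi&=-\tfrac12Z'C+\sin s,\\
C_\theta&=\tfrac12W'S-\cos s, & S_\theta&=-\tfrac12W'C+\sin s .
\end{align*}
Put $D_\pm=C\cos s/P\pm S\sin s/M$. Since $s_\phi=Z'/2$ and $s_\theta=-W'/2$, we find
\begin{align*}
t_\phi&=\frac PM\,(1-Z'D_+), & x_\phi&=-\frac MP\,(1-Z'D_+),\\
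t_\theta&=\frac PM\,(1-W'D_-), & x_\theta&=\frac MP\,(1-W'D_-),
\end{align*}
which proves the claim.
\end{proof}

\begin{rem}
For (\ref{psys}) the hodograph equation is $t_{\xi\xi}=c^2t_{\sigma\sigma}$, which is
also the equation (\ref{cons}) for conserved densities. Where $W$ and $Z$ are monotone,
the first formula in (\ref{tx}) thus deforms the density $\theta(w)+\phi(z)$ of the
linear equation into an exact density of the nonlinear one. The choice (\ref{speed})
comes from spectral theory. The substitution $\psi=\sqrt c\,t$ leads to a wave equation
with the potential $-2(\log P)''$. This potential is of von Neumann--Wigner type
\cite{NW}, and is obtained from zero by double commutation \cite{GT}. Other stress laws
with explicit hodograph solutions are well known; see, e.g., \cite{SV}.
\end{rem}

The corrections in (\ref{tx}) are periodic when $W$ and $Z$ are periodic and $e^{iW}$
and $e^{iZ}$ have zero mean. This linear condition on the distribution of the values of
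$W$ and $Z$ leads to our first result.

\begin{theorem}\label{thmA}
For all large $L$, the stress law (\ref{stress})--(\ref{speed}), restricted to
$|s|\le2\pi/3$, has the following properties.
\begin{enumerate}[i)]
\item It is real analytic, $p'>0$, and $p''$ has exactly two zeros, both simple. It
extends to a smooth law on $\RR$ with $p'>0$ and no further zero of $p''$.
\item System (\ref{psys}) has a non-constant real analytic solution $u=(\xi,\sigma)$ on
$\RR^2$, with $|s|<2\pi/3$, which is $4\pi$-periodic in $x$ and in $t$. It satisfies
$\sigma(t,0)=\sigma(t,2\pi)=0$.
\end{enumerate}
Consequently $u$ does not decay, and the functions $u(kt,kx)$ form a bounded sequence of
smooth solutions, satisfying all entropy equalities, with no subsequence convergent in
$L^1_{\rm loc}$.
\end{theorem}

\begin{proof}
i) We have $p''=2c^2\,\dd c/\dd s$ and
\[
P^2\,(M/P)'=\sin2s-2(L+s)\cos2s .
\]
After division by $2L$, the right side converges in $C^1$ to $-\cos2s$ as $L\to\infty$.
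On $|s|\le2\pi/3$ this limit has only the simple zeros $\pm\pi/4$, and it is positive at
both ends. So $p''$ has exactly two zeros, both simple. To extend the law, continue $c$
on both sides with positive derivative and positive finite limits.

ii) Let $Z(\phi)=\rho\tanh(\kappa\cos\phi)/\tanh\kappa$. Since $Z(\phi+\pi)=-Z(\phi)$,
the mean of $\sin Z$ is zero. The mean of $\cos Z$ is $1$ for $\rho=0$, and tends to
$\cos\rho$ as $\kappa\to\infty$. Fix $\kappa$ so large that it is negative for
$\rho=2\pi/3$, and then fix $\rho\in(0,2\p/3)$ at which it vanishes. Take
$W(\theta)=-Z(\theta)$. Then $|s|\le\rho$, and both $e^{iZ}$ and $e^{iW}$ have zero mean.
Therefore $C$ and $S$ are analytic, $2\pi$-periodic in $\theta$ and in $\phi$, and
independent of $L$.

It follows that the map $(\theta,\phi)\mapsto(t,x)$ differs from
$(\theta+\phi,\theta-\phi)$ by $O(1/L)$ in $C^1(\RR^2)$. For large $L$ it is an analytic
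diffeomorphism of $\RR^2$. By Proposition \ref{exact}, $\dd x=-c\,\dd t$ on the lines
$\theta=$ const and $\dd x=c\,\dd t$ on the lines $\phi=$ const. Hence $w=W(\theta)$ and
$z=Z(\phi)$ solve (\ref{diag}), and so give a solution of (\ref{psys}).

Increasing $\theta$ or $\phi$ by $2\pi$ leaves $(w,z)$ unchanged and translates $(t,x)$
by $(2\pi,2\pi)$ or $(2\pi,-2\pi)$, respectively. This gives the periods. Exchanging
$\theta$ and $\phi$ preserves $s,S,t$ and reverses the signs of $\sigma,C,x$. Thus
$\sigma$ is odd in $x$, and by periodicity it vanishes at $x=0$ and $x=2\pi$.

Finally, $u(kt,kx)$ converges weakly to the mean of $u$. Its $L^1$ distance from that
mean on a period cell is positive and independent of $k$.
\end{proof}

\begin{rem}
In terms of the displacement $y$, with $y_x=\xi$ and $y_t=-\sigma$, we have found a free
periodic vibration of the string $y_{tt}=p(y_x)_x$ with fixed ends. The number of
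inflection points cannot be lowered, by DiPerna's theorem. The curves on which genuine
nonlinearity fails are two lines $z-w=$ const. So it does not help to assume that such
curves are finite in number and transversal to both characteristic directions.
\end{rem}

\section{The solutions of Tartar's equation}\label{s4}

We return to a general system. For a probability measure $\nu$ on $Q$, let
\[
R=[w_-,w_+]\times[z_-,z_+]
\]
be the smallest rectangle containing its support.

\subsection{The mean characteristic speed}
Fix a base line $z=z_*$. For each $y$ let $\Theta^y=(\eta^y,q^y)$ be the pair with
Goursat data $\beta(y,\cdot)=0$ and $\alpha(\cdot,z_*)=\mu(\cdot,z_*)-\lambda(y,z_*)$. It
is smooth in $(y,w,z)$, and (\ref{ab}) gives
\begin{equation}\label{theta}
\begin{aligned}
&\eta^y=1,\quad q^y=\lambda(y,z_*) &&\text{on } z=z_*,\\
&\eta^y=e(y,z):=\exp\int_{z_*}^z\frac{\lambda_z}{\Delta}(y,z')\,\dd z',\quad
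q^y=\lambda\eta^y &&\text{on } w=y .
\end{aligned}
\end{equation}
The next lemma is essentially due to Serre \cite{Se}. The discontinuous pairs in its
proof are those of \cite{PT}.

\begin{lemma}\label{mean}
Let $\nu$ solve Tartar's equation, with $w_-<w_+$. There is a number $\bar\lambda$, with
$|\bar\lambda|\le\max_Q|\lambda|$, such that $\av{q-\bar\lambda\eta}=0$ for every pair
whose $\beta$ vanishes on a segment $\{y\}\times[z_-,z_+]$, $w_-\le y\le w_+$.
\end{lemma}

\begin{proof}
Take $z_*=z_-$, and put $\Theta^y_+=\mathbf 1_{w>y}\Theta^y$ and
$\Theta^y_-=\mathbf 1_{w\le y}\Theta^y$. For smooth $\chi$, the integral
$\int\chi(y')\Theta_+^{y'}\dd y'$ is a pair, because $q^y=\lambda\eta^y$ on $w=y$. Letting
$\chi$ concentrate at $y$ from the right shows that $\Theta^y_\pm$ are bounded pointwise
limits of pairs.

If $y\le y'$, the product of any component of $\Theta^y_-$ with any component of
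$\Theta^{y'}_+$ is zero. By (\ref{tartar}), the vectors $\av{\Theta^y_-}$ and
$\av{\Theta^{y'}_+}$ are then parallel. By (\ref{theta}) and the minimality of $R$, the
first component of $\av{\Theta^y_-}$ is positive for $y$ slightly above $w_-$. The same
holds for $\av{\Theta^{y'}_+}$ when $y'$ is slightly below $w_+$. Therefore all the
vectors $\av{\Theta^y_\pm}$, $w_-<y<w_+$, are multiples of a single vector
$(1,\bar\lambda)$. So is $\av{\Theta^y}$, for $w_-\le y\le w_+$ by continuity. Letting
$y\downarrow w_-$ in $\av{\Theta^y_-}$ and using (\ref{theta}) gives the bound on
$\bar\lambda$.

Now let a pair have $\beta=0$ on $\{y_0\}\times[z_-,z_+]$, and put $\chi=\eta(\cdot,z_-)$.
By uniqueness in the Goursat problem, it coincides on $R$ with
\[
\chi(y_0)\Theta^{y_0}+\int_{y_0}^{w_+}\chi'(y)\Theta^y_+\,\dd y
-\int_{w_-}^{y_0}\chi'(y)\Theta^y_-\,\dd y .
\]
Its mean is thus a multiple of $(1,\bar\lambda)$.
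\end{proof}

Symmetrically, if $z_-<z_+$ there is $\bar\mu$ such that $\av{\bar\mu\eta-q}=0$ whenever
$\alpha$ vanishes on a horizontal segment crossing $R$.

\begin{rem}\label{dip}
If $w_-<w_+$, then $\lambda_w$ vanishes somewhere on each vertical side of $R$. This is
DiPerna's argument. For $y\le w\le y'$, (\ref{ab}) and (\ref{theta}) give
\[
\eta^yq^{y'}-\eta^{y'}q^y=(y'-y)\,e^2\lambda_w+O\big((y'-y)^2\big).
\]
The means of $\Theta^y_+$ and $\Theta^{w_+}$ are parallel, so with $y'=w_+$ the integral
of this expression over $\{w>y\}$ is zero. For $y$ near $w_+$ this is impossible if
$\lambda_w$ has a strict sign on the right side of $R$. The left side is treated in the
same way.
\end{rem}

\subsection{Hodograph cells}
Let $R$ have non-empty interior. Equation (\ref{hod}) is a system of the form
(\ref{gour}) for $(X,Y)=(t_w,t_z)$. Take the lower left corner of $R$ as base point, and
replace $\chi(w)\,\dd w$ in (\ref{rep}) by a finite signed measure $m$ on $[w_-,w_+]$. We
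obtain a generalized solution $a$ of (\ref{hod}), with
\begin{equation}\label{acell}
\begin{aligned}
a_w&=g(w,z)\,m(\dd w)+\Big(\int_{[w_-,w]}K_1(y,w,z)\,m(\dd y)\Big)\dd w,\\
a_z&=\int_{[w_-,w]}K_2(y,w,z)\,m(\dd y).
\end{aligned}
\end{equation}
Thus $a_w$ is a measure on each horizontal segment, and $a_z$ is a bounded function. We
call $a$ a {\em horizontal cell} if
\begin{equation}\label{cellcond}
m([w_-,w_+])=1\qquad\text{and}\qquad a_z(w_+,z)=0\quad\text{for }z_-\le z\le z_+ .
\end{equation}
In other words, $a$ solves the hodograph equation and passes from the constant $0$ on the
left of $R$ to the constant $1$ on its right.

Exchanging $w$ and $z$, a measure $n$ on $[z_-,z_+]$ defines a solution $b$. It is a
{\em vertical cell} if $n$ has total mass $1$ and $b_w(\cdot,z_+)=0$. The product
$a_wb_z$ is the measure on $R$ obtained by multiplying out the two expressions. It is a
sum of bounded Borel multiples of $m\otimes n$, $m\otimes\dd z$, $\dd w\otimes n$ and
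$\dd w\,\dd z$.

\begin{theorem}\label{thmB}
A probability measure $\nu$ on $Q$ solves Tartar's equation if and only if one of the
following holds.
\begin{enumerate}[i)]
\item $R$ is a point.
\item $R$ is a horizontal segment on which $\lambda$ is constant, or a vertical segment
on which $\mu$ is constant.
\item $R$ has non-empty interior, and there are a horizontal cell $a$ and a vertical cell
$b$ on $R$ such that
\begin{equation}\label{formula}
\nu=\frac{\mu-\lambda}{\bar\mu-\bar\lambda}\,\big(a_wb_z+a_zb_w\big).
\end{equation}
Here $\bar\mu=\int\mu\,a_w$ and $\bar\lambda=\int\lambda\,b_z$, the integrals being taken
along any horizontal and any vertical segment crossing $R$, and $\bar\mu\ne\bar\lambda$.
\end{enumerate}
\end{theorem}

\noindent The proof is given in Appendix \ref{app}.

\begin{rem}
For a linearly degenerate system $A=B=0$. Every $m$ and $n$ of mass one then define
cells, and (\ref{formula}) is Serre's weighted tensor product. Theorem \ref{thmA} shows
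that case iii) also occurs with no linear degeneracy at all. Up to normalization, its
cells are the parts of $t$ in (\ref{tx}) which come from $\theta$ and from $\phi$.
\end{rem}

\section{Deformation by conserved densities and generic compactness}\label{s5}

Let $f_0$ be a flux on an open set $\Omega$, and let $K$ be a compact subset of the
interior of one of its characteristic rectangles. Every $f$ in a small neighbourhood
$\mathcal U$ of $f_0$ in $C^\infty(\Omega)$ has a nearby characteristic rectangle with
$K$ in its interior. Its Riemann invariants can be chosen to depend continuously on $f$,
by integrating the eigenvector fields from two fixed transversal arcs. We denote by
$\mathcal G$ the set of $f\in\mathcal U$ such that
\begin{enumerate}[a)]
\item $f$ is of finite type at every point of $K$;
\item every solution of Tartar's equation supported in $K$ is a point mass.
\end{enumerate}

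\begin{prop}\label{local}
Let $f_j\to f$ in $\mathcal U$. Let $\nu_j$ be solutions of Tartar's equation for $f_j$,
supported in $K$, which are not point masses. If $\nu_j$ converges weakly to the point
mass at $u_*$, then $f$ is not of finite type at $u_*$.

In particular, a state at which $f$ is of finite type has a neighbourhood which carries
only point-mass solutions.
\end{prop}

\begin{proof}
Write $u_*=(w_*,z_*)$, and use $z=z_*$ as base line. After passing to a subsequence and
possibly exchanging the two fields, the rectangle of $\nu_j$ projects onto a
non-degenerate $w$-interval $I_j$, and the numbers $\bar\lambda_j$ of Lemma \ref{mean}
converge to some $\bar\lambda$. There are $y_j\in I_j$ with $y_j\to w_*$. Form the pairs
$\Theta^y$ for $f_j$, and put
\[
G_j(y)=\int\big(q^y-\bar\lambda_j\eta^y\big)\,\dd\nu_j .
\]
By Lemma \ref{mean}, $G_j$ vanishes on $I_j$, so all its derivatives vanish at $y_j$. By
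(\ref{theta}), $G_j$ converges in $C^\infty$ to $\lambda(y,z_*)-\bar\lambda$. Hence all
the $w$-derivatives of $\lambda$ vanish at $u_*$. For the last assertion take $f_j=f$.
\end{proof}

The law of Theorem \ref{thmA} is everywhere of finite type. Compactness therefore holds
near each of its states, although it fails on their union. The next result shows that
such laws are exceptional among all systems.

\begin{theorem}\label{thmC}
The set $\mathcal G$ is open and dense in $\mathcal U$. The same is true within the class
of systems in Darboux form, with the $C^\infty$ topology on the Hamiltonian.
\end{theorem}

\begin{proof}
{\em Openness.} Condition a) is open because $K$ is compact. Let $f\in\mathcal G$, and
suppose that b) fails for a sequence $f_j\to f$, with measures $\nu_j$. A subsequence
converges weakly. Every pair for $f$ is a uniform limit on $K$ of pairs for $f_j$, by the
continuity of the Goursat problem. So the limit solves Tartar's equation for $f$, and is
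a point mass. This contradicts Proposition \ref{local}.

\smallskip
{\em The space of deformations.} Fix $f\in\mathcal U$ and its rectangle $Q$. Put
$\Gamma=\lambda_z/\Delta$ and $\Gamma'=\mu_w/\Delta$. The conserved densities are the
solutions of $\eta_{wz}=\Gamma\eta_w-\Gamma'\eta_z$. Let $\mathcal F$ be the Fr\'echet
space of smooth solutions on $Q$ of Tsarev's equations for commuting flows \cite{Ts},
\begin{equation}\label{tsarev}
\tilde\lambda_z=\Gamma(\tilde\mu-\tilde\lambda),\qquad
\tilde\mu_w=\Gamma'(\tilde\mu-\tilde\lambda).
\end{equation}
For each of them, and each density $\eta$, the form
$\tilde\lambda\eta_w\,\dd w+\tilde\mu\eta_z\,\dd z$ is closed. Taking for $\eta$ the
components of $u$ defines a flux $\tilde f$ with the same Riemann invariants as $f$ and
with speeds $\tilde\lambda,\tilde\mu$. On the open set $\mathcal F_+$ where
$\tilde\lambda<\tilde\mu$, which contains $(\lambda,\mu)$, all these systems have the
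same densities.

If $f$ is in Darboux form, then $D\tilde f$ is at each point a combination of $Df$ and
the identity, so its diagonal entries are equal. Hence $\tilde f=(F_\sigma,F_\xi)$, where
$F$ solves (\ref{cons}). In this case we are deforming the Hamiltonian by its own
conserved densities.

It suffices to show that a) and b) hold on $Q$ for a dense subset of $\mathcal F_+$.
Indeed, the perturbation of $f$, or of $H$, can then be multiplied by a cut-off equal to
one on a smaller rectangle containing $K$.

\smallskip
{\em Density.} Fix a base line. By (\ref{theta}), the densities $\eta^y$ are the same for
all members of $\mathcal F_+$. Their fluxes are linear in the speeds:
\begin{equation}\label{qy}
\tilde q^y(w,z)=\tilde\lambda(y,z)\,e(y,z)
+\int_y^w\tilde\lambda(w',z)\,\eta^y_w(w',z)\,\dd w' .
\end{equation}
For $j\ge1$ let $\mathcal B_j$ consist of the members of $\mathcal F_+$ with at least one
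of the following properties:
\begin{enumerate}[1.]
\item all the $w$-derivatives of $\tilde\lambda$ vanish at some point of $Q$;
\item there are a probability measure on $Q$, a number
$|\bar\lambda|\le\max|\tilde\lambda|$ and an interval $I$ of length $1/j$ such that
$\av{\tilde q^y-\bar\lambda\eta^y}=0$ for all $y\in I$.
\end{enumerate}
By compactness, $\mathcal B_j$ is closed in $\mathcal F_+$. We show that its interior is
empty.

Let $(\lambda_k,\mu_k)\in\mathcal F$ have Goursat data $\lambda_k(\cdot,z_*)=\cos kw$ and
$\mu_k(w_*,\cdot)=0$. Its $C^i$ norm is $O(k^i)$. In (\ref{rep}) we have $g=1/e$, so an
integration by parts gives
\begin{equation}\label{wkb}
\partial_w^i\lambda_k=k^i\Big(\frac{\cos(kw+i\pi/2)}{e(w,z)}+O(1/k)\Big),\qquad i\ge0 .
\end{equation}
By (\ref{qy}), the corresponding flux of $\eta^y$ is $\cos ky+O(1/k)$, uniformly in $y$
and on $Q$.

Given a member $(\tilde\lambda,\tilde\mu)$ of $\mathcal F_+$ and an integer $N\ge1$, add
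to it $\kappa(\lambda_k,\mu_k)$, with $\kappa=k^{1/2-N}$. This perturbation tends to zero
in $C^{N-1}$ as $k\to\infty$. By (\ref{wkb}), for large $k$ the $w$-derivatives of orders
$N$ and $N+1$ of $\tilde\lambda+\kappa\lambda_k$ have no common zero. This excludes
property 1. Property 2 would give
\[
G(y)+\kappa\big(\cos ky+O(1/k)\big)=0\quad\text{on }I,\qquad
G(y)=\av{\tilde q^y-\bar\lambda\eta^y},
\]
where $\tilde q^y$ is the unperturbed flux. The $C^N$ norm of $G$ is bounded
independently of $k$, $\bar\lambda$ and the measure. Take the $N$-th finite difference
over $N+1$ consecutive points of $I\cap(\pi/k)\mathbb Z$. We obtain
$\kappa\,(2^N+O(1/k))=O(k^{-N})$, which is false for large $k$. Since $N$ is arbitrary,
$\mathcal B_j$ has empty interior.

The same holds for the sets obtained by exchanging the two fields. By Baire's theorem,
the complement of the union of all these sets is dense in $\mathcal F_+$. Its members
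satisfy a) by construction, and b) by Lemma \ref{mean}.
\end{proof}

For $f\in\mathcal G$, every sequence with values in $K$ and with entropy productions
precompact in $H^{-1}_{\rm loc}$ is thus precompact in $L^1_{\rm loc}$. If there is a
uniformly convex density, this applies to the entropy solutions with values in $K$. By
\cite{CF}, those which are periodic in $x$ then decay to their mean.

\subsection{Two-layer flows}
The Hamiltonian of the two-layer model studied in \cite{CFO} is
\[
H_r=\frac14\Big(\frac{(1-\xi^2)\sigma^2}{1-r\xi}+\xi^2\Big),
\]
where $r$ measures the density contrast. The Boussinesq system $r=0$ is strictly
hyperbolic in the square $|\xi|,|\sigma|<1$, but it is not genuinely nonlinear there.

\begin{cor}
Let $K$ be a compact subset of the interior of a characteristic rectangle of $H_0$ in
this square. Then, for all sufficiently small $r$, every solution of Tartar's equation
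for $H_r$ supported in $K$ is a point mass.
\end{cor}

\begin{proof}
For $r=0$ the Riemann invariants are $w=\arcsin\xi-\arcsin\sigma$ and
$z=\arcsin\xi+\arcsin\sigma$. They satisfy $|w|+|z|<\pi$, and
\[
\lambda=\tfrac14(\cos z-3\cos w),\qquad \mu=\tfrac14(3\cos z-\cos w).
\]
Thus $\lambda_w$ vanishes only on $w=0$ and $\mu_z$ only on $z=0$, and these zeros are
simple. The system is of finite type, and Remark \ref{dip} excludes both $w_-<w_+$ and
$z_-<z_+$. Hence $H_0$ belongs to $\mathcal G$, which is open by Theorem \ref{thmC}.
\end{proof}

\section{Conclusions and discussion}

The scalar criterion for compactness does not extend to systems of two conservation laws.
It fails for an analytic nonlinear wave equation with two simple inflection points, which
can be taken as close to the linear one as we wish. Apart from linear degeneracy, the only
obstruction to reducing the Young measure is a pair of hodograph cells. For systems of
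finite type this obstruction is absent at small amplitude, and for an open and dense set
of systems it is absent altogether.

Some questions are not decided here. The oscillations of Theorem \ref{thmA} are present in
the initial data, and we have not shown that they can arise from strongly convergent data.
Theorem \ref{thmB} describes the solutions of Tartar's equation, but we do not know whether
each of them is generated by a sequence of solutions of (\ref{sys}). The deformations used
in Theorem \ref{thmC} leave the class (\ref{psys}), so density among stress laws alone is
not claimed. Finally, all the compactness statements assume that the solutions stay in $K$;
such a bound has to come from a separate argument, for instance an invariant region.

\appendix
\section{Proof of Theorem \ref{thmB}}\label{app}

Case i) is trivial. In Steps 1--4, $R$ has non-empty interior. Segments are treated in
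Step 5.

\paragraph{Step 1. Green's formulas.}
Let $a$ and $b$ be defined by arbitrary measures $m$ and $n$, as in (\ref{acell}). For
every pair and every $y\in[w_-,w_+]$,
\begin{equation}\label{G1}
\int_{w=y}\beta\,b_z=\int_{[z_-,z_+]}\beta(w_-,z)\,n(\dd z)
-\int_{w_-}^y(\alpha\,b_w)(w,z_+)\,\dd w ,
\end{equation}
and a symmetric formula holds for $a$. Given two pairs, let $\Phi(w,z)$ be the integral of
$\alpha_1a_w$ over $[w_-,w]\times\{z\}$. Then
\begin{equation}\label{G2}
\iint_R\big(\alpha_1\beta_2\,a_wb_z-\alpha_2\beta_1\,a_zb_w\big)
=\int_{w=w_+}\Phi\,\beta_2\,b_z+\int_{w_-}^{w_+}(\Phi\,\alpha_2\,b_w)(w,z_+)\,\dd w .
\end{equation}

Suppose first that $m$ and $n$ have smooth densities. Then $a_z=0$ on the left side of
$R$ and $b_w=0$ on its bottom side. Formula (\ref{G1}) is Stokes' theorem for the closed
form (\ref{form}) with $t=b$. Moreover $\dd\Phi=\alpha_1a_w\,\dd w-\beta_1a_z\,\dd z$, and
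(\ref{G2}) is Stokes' theorem for $\Phi\,(\alpha_2b_w\,\dd w-\beta_2b_z\,\dd z)$.

By (\ref{acell}) and Fubini's theorem, each term in these formulas is the integral of a
continuous function against $m$, $n$ or $m\otimes n$. The general case therefore follows
by weak approximation of $m$ and $n$ by smooth densities with bounded total variation.

\paragraph{Step 2. Cells give solutions.}
Let $a$ and $b$ be cells. By (\ref{G1}) and its counterpart, the functionals
\[
\ell_a(\eta,q)=\int_{z={\rm const}}\alpha\,a_w,\qquad
\ell_b(\eta,q)=\int_{w={\rm const}}\beta\,b_z
\]
do not depend on the segment. In (\ref{G2}) the last term vanishes, and $\Phi$ equals
$\ell_a(\eta_1,q_1)$ on the right side of $R$. Subtract from (\ref{G2}) the same formula
with the two pairs exchanged, and use (\ref{det}). With $\nu_0=\Delta\,(a_wb_z+a_zb_w)$
we obtain
\begin{equation}\label{bil}
\int(\eta_1q_2-\eta_2q_1)\,\dd\nu_0
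=\ell_a(\eta_1,q_1)\,\ell_b(\eta_2,q_2)-\ell_a(\eta_2,q_2)\,\ell_b(\eta_1,q_1).
\end{equation}
On the constant pair $(0,1)$ we have $(\ell_a,\ell_b)=(-1,1)$, and on $(1,0)$ we have
$(\ell_a,\ell_b)=(\bar\mu,-\bar\lambda)$. Inserting these pairs in (\ref{bil}) gives
\[
\int\eta\,\dd\nu_0=\ell_a+\ell_b,\qquad
\int q\,\dd\nu_0=\bar\lambda\,\ell_a+\bar\mu\,\ell_b .
\]
If $\nu=\nu_0/(\bar\mu-\bar\lambda)$, both sides of (\ref{tartar}) are then equal to the
right side of (\ref{bil}) divided by $\bar\mu-\bar\lambda$. So iii) is sufficient.

\paragraph{Step 3. A density property.}
Consider two pairs with Goursat data
\begin{equation}\label{EN}
\alpha_1(\cdot,z_-)=\chi,\quad \beta_1(w_-,\cdot)=0,\qquad
\alpha_2(\cdot,z_-)=0,\quad \beta_2(w_-,\cdot)=\psi .
\end{equation}
By (\ref{rep}) and its counterpart,
$\alpha_1\beta_2-\alpha_2\beta_1=\mathcal V(\chi\otimes\psi)$, where
\begin{align*}
\mathcal VF(w,z)=k_0F(w,z)&+\int_{w_-}^wk_1F(y,z)\,\dd y+\int_{z_-}^zk_2F(w,y')\,\dd y'\\
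&+\int_{w_-}^w\!\int_{z_-}^zk_3F(y,y')\,\dd y'\,\dd y .
\end{align*}
The kernels are smooth and $k_0>0$. In the norm $\sup e^{-N(w+z)}|F|$ the three integral
terms have norm $O(1/N)$, so $\mathcal V$ is invertible on $C(R)$. By (\ref{det}), the
functions $\eta_1q_2-\eta_2q_1$ formed from the pairs (\ref{EN}) span a dense subspace of
$C(R)$.

\paragraph{Step 4. Solutions give cells.}
Let $\nu$ solve Tartar's equation, and put $\ell(\eta,q)=\av{q-\bar\lambda\eta}$, with
$\bar\lambda$ from Lemma \ref{mean}. By that lemma, $\ell$ depends only on the restriction
of $\beta$ to the left side of $R$. Using the solution with $\alpha(\cdot,z_-)=0$, we see
that $|\ell|$ is bounded by a constant times the supremum of this restriction. Hence
\[
\ell(\eta,q)=\int\beta(w_-,z)\,n(\dd z)
\]
for a finite signed measure $n$ on $[z_-,z_+]$. The pair $(0,1)$ shows that $n$ has total
mass $1$.

Let $b$ be defined by $n$. Apply (\ref{G1}) with $y=w_+$ to a pair with
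$\beta(w_+,\cdot)=0$ and with $\alpha(\cdot,z_+)$ arbitrary. The left side is zero, and
$\ell=0$ by Lemma \ref{mean}. Therefore $b_w(\cdot,z_+)=0$. Thus $b$ is a vertical cell and
$\ell_b=\av{q-\bar\lambda\eta}$. The pair $(1,0)$ gives $\bar\lambda=\int\lambda\,b_z$. In
the same way we obtain a horizontal cell $a$ with $\ell_a=\av{\bar\mu\eta-q}$ and
$\bar\mu=\int\mu\,a_w$.

Suppose that $\bar\mu=\bar\lambda$. Then the means of the two pairs (\ref{EN}) are both
multiples of $(1,\bar\lambda)$, and (\ref{tartar}) gives $\av{\eta_1q_2-\eta_2q_1}=0$. By
Step 3 this forces $\nu=0$, which is absurd. Hence $\bar\mu\ne\bar\lambda$.

With these expressions for $\ell_a$ and $\ell_b$, the right side of (\ref{bil}) equals
\[
(\bar\mu-\bar\lambda)\big(\av{\eta_1}\av{q_2}-\av{\eta_2}\av{q_1}\big).
\]
By (\ref{tartar}), the measure $(\bar\mu-\bar\lambda)\nu-\nu_0$ annihilates every function
$\eta_1q_2-\eta_2q_1$. By Step 3 it is zero, which is (\ref{formula}).

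\paragraph{Step 5. Segments.}
Let $z_-=z_+$ and $w_-<w_+$, and take $z_*=z_-$. If $\nu$ solves Tartar's equation, Lemma
\ref{mean} and (\ref{theta}) give
\[
0=\av{q^y-\bar\lambda\eta^y}=\lambda(y,z_-)-\bar\lambda,\qquad w_-\le y\le w_+ .
\]
So $\lambda$ is constant on $R$. Conversely, if $\lambda$ is constant on $R$, then
$q-\lambda\eta$ is constant on $R$ for every pair, and (\ref{tartar}) holds for every
probability measure on $R$. Vertical segments are treated symmetrically. \hfill$\square$

\begin{thebibliography}{99}
\bibitem{CFO} R. Camassa, G. Falqui, G. Ortenzi, Two-layer interfacial flows beyond the
Boussinesq approximation: a Hamiltonian approach, arXiv:1512.07498.
\bibitem{CF} G.-Q. Chen, H. Frid, Decay of entropy solutions of nonlinear conservation
laws, {\em Arch. Ration. Mech. Anal.} 146 (1999).
\bibitem{CLL} G.-Q. Chen, B.-H. Li, T.-H. Li, Entropy solutions in $L^\infty$ for the Euler
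equations in nonlinear elastodynamics and related equations, {\em Arch. Ration. Mech.
Anal.} 170 (2003).
\bibitem{Da} C. M. Dafermos, {\em Hyperbolic Conservation Laws in Continuum Physics}, 4th
ed., Springer, 2016.
\bibitem{DiP} R. J. DiPerna, Convergence of approximate solutions to conservation laws,
{\em Arch. Ration. Mech. Anal.} 82 (1983).
\bibitem{GT} F. Gesztesy, G. Teschl, On the double commutation method, {\em Proc. Amer.
Math. Soc.} 124 (1996).
\bibitem{GL} J. Glimm, P. D. Lax, Decay of solutions of systems of nonlinear hyperbolic
conservation laws, {\em Mem. Amer. Math. Soc.} 101 (1970).
\bibitem{Gre} J. M. Greenberg, Smooth and time-periodic solutions to the quasilinear wave
equation, {\em Arch. Ration. Mech. Anal.} 60 (1975).
\bibitem{GR} J. M. Greenberg, M. Rascle, Time-periodic solutions to systems of conservation
laws, {\em Arch. Ration. Mech. Anal.} 115 (1991).
\bibitem{Gri} G. Gripenberg, Compensated compactness and one-dimensional elastodynamics,
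{\em Ann. Scuola Norm. Sup. Pisa} 22 (1995).
\bibitem{KM} S. Klainerman, A. Majda, Formation of singularities for wave equations
including the nonlinear vibrating string, {\em Comm. Pure Appl. Math.} 33 (1980).
\bibitem{Lax} P. D. Lax, Development of singularities of solutions of nonlinear hyperbolic
partial differential equations, {\em J. Math. Phys.} 5 (1964).
\bibitem{NW} J. von Neumann, E. Wigner, \"Uber merkw\"urdige diskrete Eigenwerte,
{\em Phys. Z.} 30 (1929).
\bibitem{PT} B. Perthame, A. E. Tzavaras, Kinetic formulation for systems of two
conservation laws and elastodynamics, {\em Arch. Ration. Mech. Anal.} 155 (2000).
\bibitem{Se} D. Serre, La compacit\'e par compensation pour les syst\`emes hyperboliques non
lin\'eaires de deux \'equations \`a une dimension d'espace, {\em J. Math. Pures Appl.} 65
(1986).
\bibitem{SV} B. R. Seymour, E. Varley, Exact solutions describing soliton-like interactions
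in a nondispersive medium, {\em SIAM J. Appl. Math.} 42 (1982).
\bibitem{Ta} L. Tartar, Compensated compactness and applications to partial differential
equations, in {\em Nonlinear Analysis and Mechanics: Heriot-Watt Symposium IV}, Pitman,
1979.
\bibitem{TY} B. Temple, R. Young, The nonlinear theory of sound, preprint, 2023.
\bibitem{Ts} S. P. Tsarev, The geometry of Hamiltonian systems of hydrodynamic type. The
generalized hodograph method, {\em Math. USSR Izv.} 37 (1991).
\end{thebibliography}
\end{document}
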